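\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Bottom of spectrum and volume entropy]{Maximal bottom of spectrum relative to volume entropy in Alexandrov geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bottom of spectrum and the volume entropy of a cocompact space satisfy $4\lambda_0\le h^2$. For several classes of Riemannian manifolds, equality is known to characterize the locally symmetric ones. We prove such characterizations for singular spaces, with no normalization of the curvature. They cover aspherical Alexandrov spaces with curvature bounded below and hyperbolic fundamental group, and irreducible geodesically complete $CAT(0)$ spaces. As an application, we obtain a differentiable pinching theorem under a lower Ricci bound whose models are all the rank one locally symmetric spaces of noncompact type.
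\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a proper geodesic space of dimension $n$. Suppose that a group $\Gamma$ acts on $X$ freely, properly discontinuously and cocompactly by isometries. The main example is the universal cover $X=\tM$ of a compact space $M$. We write $\vol=\cH^n$, and $\Lip f$ for the pointwise Lipschitz constant of $f$. The bottom of spectrum and the volume entropy are
\[
\lambda_0=\inf_f\frac{\int_X(\Lip f)^2\,d\vol}{\int_X f^2\,d\vol},
\qquad
h=\lim_{R\to\infty}\frac{\ln\vol(B_R(o))}{R},
\]
where $f$ runs over Lipschitz functions with compact support. Testing with $e^{-s\,d(o,\cdot)/2}$, $s>h$, gives Brooks' inequality \cite{Br}
\begin{equation}\label{brooks}
4\lambda_0\le h^2 .
\end{equation}

If the curvature is at least $-1$, then also $h\le n-1$. Ledrappier--Wang \cite{LW} settled the equality case of this last bound for manifolds, and Jiang settled it for Alexandrov spaces.

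\begin{thm}[\cite{J}]\label{thm:jiang}
A compact $n$-dimensional Alexandrov space with curvature $\ge-1$ and $h=n-1$ is a hyperbolic manifold. In particular this holds if $\lambda_0(\tM)=(n-1)^2/4$.
\end{thm}

This was extended to $RCD$ spaces in \cite{CDN}. Chen--Rong--Xu \cite{CRX} proved the corresponding pinching theorem for manifolds of bounded diameter. All these results compare $h$ with the curvature bound, so they detect only real hyperbolic space.

In contrast, \eqref{brooks} involves no curvature, and it is an equality on every symmetric space of noncompact type (see \cite{W}). Ledrappier \cite{L1} showed that a closed negatively curved manifold with $4\lambda_0=h^2$ is \emph{asymptotically harmonic}. For a manifold without conjugate points, this means that all Busemann functions of the universal cover are $C^2$ and have the same constant Laplacian. Such manifolds are classified by the following theorem, which builds on \cite{FL,BFL,BCG}.

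\begin{thm}[Zimmer, {\cite[Theorem 1]{Z}}]\label{thm:zimmer}
Let $M$ be a closed asymptotically harmonic manifold. If $\tM$ is Gromov hyperbolic, or if $M$ has nonpositive curvature, then $M$ is flat or a rank one locally symmetric space of noncompact type.
\end{thm}

Using it, Zimmer \cite{Z} characterized equality in \eqref{brooks} for visibility manifolds without conjugate points, and Ledrappier--Shu \cite{LS} did so for manifolds without focal points. See \cite{JWZ} for a related rigidity of the Cheeger constant. These theorems concern smooth metrics without conjugate points. Can a singular space attain equality in \eqref{brooks}? Is the equality stable? We answer these questions under a one-sided curvature bound.

\begin{thm}\label{thm:lower}
Let $n\ge2$ and $K\in\bR$, and let $(X,d,\cH^n)$ be an $RCD(K,n)$ space, for instance an $n$-dimensional Alexandrov space with curvature bounded below. Suppose that $\Gamma$ is word hyperbolic and that $\partial\Gamma$ has topological dimension at least $n-1$. Then $4\lambda_0=h^2$ if and only if $X$ is isometric to a rank one symmetric space of noncompact type.
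\end{thm}

\begin{cor}\label{cor:alex}
Let $M$ be a compact aspherical Alexandrov space of dimension $n\ge 2$ with curvature bounded below and $\partial M=\emptyset$. If $\pi_1(M)$ is word hyperbolic and $4\lambda_0=h^2$, then $M$ is a smooth locally symmetric manifold of negative curvature.
\end{cor}

Under an upper curvature bound, no hyperbolicity is needed and higher rank is included.

\begin{thm}\label{thm:upper}
Let $M$ be a compact, geodesically complete, locally $CAT(0)$ space of dimension $n\ge2$ with $4\lambda_0=h^2$.

(1) If $\tM$ contains a periodic rank one geodesic, for instance if $M$ is locally $CAT(-1)$, then $\tM$ is a rank one symmetric space of noncompact type.

(2) If $\tM$ is not a nontrivial metric product, then $\tM$ is a symmetric space of noncompact type.
\end{thm}

Since Theorem \ref{thm:lower} applies to noncollapsed limit spaces, it has a consequence for smooth manifolds. It is an analogue of the pinching theorem of \cite{CRX} in which the models may also be complex, quaternionic or Cayley hyperbolic.

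\begin{thm}\label{thm:pinch}
Given $n\ge2$ and $D,\eta>0$, there is $\eps>0$ with the following property. Let $M$ be a closed aspherical Riemannian $n$-manifold with word hyperbolic fundamental group such that
\[
Ric\ge-(n-1),\qquad \operatorname{diam}M\le D,\qquad 4\lambda_0(\tM)\ge h^2-\eps .
\]
Then $M$ is diffeomorphic, and $\eta$-close in the Gromov--Hausdorff distance, to a locally symmetric manifold of negative curvature.
\end{thm}

\begin{remark}
The dimension assumption in Theorem \ref{thm:lower} cannot be dropped. The product of a closed hyperbolic manifold with any compact simply connected Alexandrov space satisfies $4\lambda_0=h^2$. We do not remove the hyperbolicity of $\Gamma$ in Theorem \ref{thm:lower}, nor the irreducibility in Theorem \ref{thm:upper}(2). The latter statement uses the recent preprint \cite{RR} on rank rigidity. Nothing else in the paper depends on it.
\end{remark}

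We now describe the approach. The proof of Theorem \ref{thm:jiang} produces one function $b$ with $|\nabla b|=1$ and $\Delta b=n-1$. This is the equality case of the Laplacian comparison, so $b$ splits the space as a warped product. Equality in \eqref{brooks} also produces a function with $|\nabla b|=1$ and $\Delta b=h$, but now nothing determines its Hessian and there is no splitting. We use all such functions together, and show that their gradients fill a round sphere at every point of $X$. The metric is then an algebraic function of their first derivatives, and elliptic regularity makes it smooth.

The last step is the following general regularity theorem, which assumes no curvature bound and no group action. A \emph{descending ray} of a $1$-Lipschitz function $b$ is a unit speed ray $\sigma$ with $b(\sigma(t))=b(\sigma(0))-t$. We put
\[
\ip{\nabla f}{\nabla g}=\tfrac14\big[(\Lip(f+g))^2-(\Lip(f-g))^2\big],
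\]
and we write $\Delta b=h$ if $\int\ip{\nabla b}{\nabla\psi}\,d\cH^n=-h\int\psi\,d\cH^n$ for all Lipschitz $\psi$ with compact support.

\begin{thm}\label{thm:general}
Let $X$ be a proper geodesic space, $n\ge2$ and $h\in\bR$. Let $\cB$ be a family of $1$-Lipschitz functions on $X$, each having a descending ray from every point. Suppose that for every $x\in X$ there is a surjective map $v_x:\cB\to S^{n-1}\subset\bR^n$ such that:

(i) for all $b,b'\in\cB$, the function $G(b,b';x)=\ip{v_x(b)}{v_x(b')}$ is continuous in $x$;

(ii) for all $y\ne z$ there is $u\in S^{n-1}$ such that, for all $b\in\cB$,
\[
b(z)-b(y)=d(y,z)\ip{v_z(b)}{u}+o(d(y,z)),
\]
where the error is uniform in $b$ and for $y,z$ in compact sets;

(iii) $\Delta b=h$ for all $b\in\cB$.

\noindent Then $X$ is isometric to a smooth Riemannian $n$-manifold. All $b\in\cB$ are smooth, and every unit tangent vector is the gradient of some $b\in\cB$.
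\end{thm}

Once $X$ is smooth, Theorem \ref{thm:zimmer} identifies it. A smoothness theorem for harmonic $RCD$ spaces, under different hypotheses, was proved by Huang \cite{H}.

Section 2 collects the background and extracts the equation $\Delta b=h$ from $4\lambda_0=h^2$. Theorem \ref{thm:general} is proved in section 3. Sections 4 and 5 treat lower and upper curvature bounds, and section 6 contains the proof of Theorem \ref{thm:pinch}.

\section{Preliminaries}

All integrals are taken with respect to $\vol$ unless another measure is shown.

\subsection{First order calculus}
We work with two classes of spaces.

(L) $(X,d,\cH^n)$ is an $RCD(K,n)$ space with full support. We may assume $K\le0$. Alexandrov spaces with curvature bounded below belong to this class \cite{P,ZZ}.

(U) $X$ is a proper, geodesically complete $CAT(0)$ space of dimension $n$.

In both classes, $\ip{\nabla f}{\nabla g}$ is almost everywhere bilinear on locally Lipschitz functions. It is local, obeys the chain and Leibniz rules, and satisfies $|\nabla f|=\Lip f$ a.e. For (L), see \cite{Ch,Gi}.

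For (U), Lytchak--Nagano \cite[Theorems 1.2--1.4]{LN} proved that $\vol$ is locally finite and nonzero. They also proved that almost every point has tangent cone $\bR^n$ and a neighborhood bi-Lipschitz to an open subset of $\bR^n$. The assertion then follows from Rademacher's theorem and metric differentiation \cite{Ki}. By \cite{Ki}, the lower density
\[
\theta(x)=\liminf_{r\to0}\frac{\vol(B_r(x))}{\omega_nr^n}
\]
equals $1$ almost everywhere, where $\omega_n$ is the volume of the unit ball in $\bR^n$.

\begin{lem}\label{lem:first}
Let $X$ be in (L) or (U), and let $u,\psi$ be Lipschitz with $\Lip u=1$ a.e. Then for a.e.\ $z$, every unit speed geodesic $\sigma$ from $z$ along which $u$ decreases at unit rate satisfies
\[
(\psi\circ\sigma)'(0)=-\ip{\nabla\psi}{\nabla u}(z).
\]
\end{lem}

\begin{proof}
For a.e.\ $z$ and all rational $\eps$ we have $(\Lip(u+\eps\psi))^2=1+2\eps\ip{\nabla\psi}{\nabla u}+\eps^2|\nabla\psi|^2$ at $z$. If $\beta$ is a limit point of the difference quotients of $\psi\circ\sigma$ at $0$, then $(1-\eps\beta)^2$ is at most this number. Let $\eps\to0$ from both sides.
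\end{proof}

\subsection{Second order calculus on $RCD$ spaces}
Let $X$ be in (L), and put $\Lambda=\sqrt{-K}$. We need the following facts.

(R1) A Sobolev function with $|\nabla f|\le L$ a.e.\ on an open set has a locally Lipschitz representative there, with $\Lip f\le L$ everywhere. This is the local Sobolev-to-Lipschitz property.

(R2) The Gram matrix of the gradients of any $n+1$ Lipschitz functions is singular almost everywhere \cite{DG}.

(R3) A continuous harmonic function on $X$ that attains its maximum is constant \cite{BB}.

(R4) If $b,b'$ are Lipschitz with unit gradient and constant Laplacian, then $|\Hess b|\le\Lambda$ a.e., and
\[
\nabla\ip{\nabla b}{\nabla b'}=\Hess b(\nabla b',\cdot)+\Hess b'(\nabla b,\cdot).
\]
These are the improved Bochner inequality and the product rule of \cite{S} and \cite[Section 3.3]{Gi}. They are localized by the cut-off functions of \cite{AMS}, as in \cite[Section 2]{J}.

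(R5) Let $b$ be as in (R4), and let $\mu_t$ be a $W_2$-geodesic whose endpoints have bounded densities and compact supports. Then $t\mapsto\int b\,d\mu_t$ is $C^2$, and its second derivative is at most $\Lambda W_2^2(\mu_0,\mu_1)$ in absolute value. This follows from (R4) and the second order differentiation formula of Gigli--Tamanini \cite{GT}.

\subsection{Horofunctions}
Fix a point $o$ in the support of $\vol$. A \emph{horofunction} is a locally uniform limit of functions $d(p_j,\cdot)-d(p_j,o)$ with $p_j\to\infty$. Horofunctions form a compact set, on which $\Gamma$ acts by $\gamma b=b\circ\gamma^{-1}-b(\gamma^{-1}o)$. Taking limits of geodesics to $p_j$, we see that a horofunction $b$ has a descending ray from every point. In particular $\Lip b\equiv1$.

Suppose that $X$ is Gromov hyperbolic. If $\sigma$ is a descending ray of $b$, then the Gromov products satisfy
\[
\lim_{j}\,(\sigma(t)\,|\,p_j)_o=\tfrac12\big(d(o,\sigma(t))+t-b(\sigma(0))\big),
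\]
and the right side tends to infinity with $t$. Hence all descending rays of $b$ have the same endpoint $e(b)\in\partial X$. The map $e$ is equivariant. It is continuous, because limits of descending rays are descending rays.

We also recall that there is a constant $C_0$ such that two rays with the same endpoint eventually stay within distance $C_0$ of each other, after a shift of parameter \cite[III.H.3.3]{BH}.

\subsection{The equality $4\lambda_0=h^2$}
For manifolds, Ledrappier \cite{L2} obtained horofunctions with $\Delta b=h$ from this equality by means of harmonic measures. The next lemma is a substitute that uses only first order calculus. The selection of a good ball is in the spirit of Liu \cite{Liu}.

\begin{lem}\label{lem:almost}
Let $X$ be in (L) or (U), with $4\lambda_0=h^2>0$. There are points $p_j\to\infty$ such that the functions $r_j=d(p_j,\cdot)$ satisfy, for every $R$,
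\begin{equation}\label{almost}
\sup_\psi\Big|\int\ip{\nabla r_j}{\nabla\psi}+h\psi\Big|\to0 .
\end{equation}
The supremum is over all $1$-Lipschitz $\psi$ supported in $B_R(o)$.
\end{lem}

\begin{proof}
Fix $R\ge\operatorname{diam}(X/\Gamma)$. Below, $C$ denotes constants that depend only on $X$, $\Gamma$ and $R$. For $h<s<h+1$ put $r=d(o,\cdot)$ and $f=e^{-sr/2}\in L^2$. Consider
\[
Q(u,w)=\int\ip{\nabla u}{\nabla w}-\lambda_0uw .
\]
This form is nonnegative on compactly supported Lipschitz functions. By a cut-off argument, it is nonnegative on their span with $f$. For Lipschitz $\psi$ with compact support we compute
\begin{equation}\label{Q}
Q(f,f)=\frac{s^2-h^2}{4}\int f^2,\qquad
Q\Big(f,\frac\psi f\Big)=-\frac s2\int\ip{\nabla r}{\nabla\psi}+h_s\psi,
\end{equation}
where $h_s=(s^2+h^2)/(2s)$.

Let $P$ be a maximal $3R$-separated subset of $\Gamma o$. The balls $B_R(p)$, $p\in P$, are disjoint, and the closed balls of radius $4R$ cover $X$. So $\int f^2$ is comparable to $\sum_Pf(p)^2$.

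Let $a_p$ be the supremum of $|\int\ip{\nabla r}{\nabla\psi}+h_s\psi|$ over $1$-Lipschitz $\psi$ supported in $B_R(p)$. Choose such a $\psi_p$ for which the integral is at least $a_p/2$. For a finite set $P'\subset P$ put
\[
g=\sum_{p\in P'}a_pf(p)^2\,\frac{\psi_p}{f},\qquad S=\sum_{p\in P'}a_p^2f(p)^2 .
\]
By \eqref{Q}, $|Q(f,g)|\ge hS/4$. Since $|\psi_p|\le2R$ and $f/f(p)$ is comparable to $1$ on $B_R(p)$, we have $Q(g,g)\le CS$. The Cauchy--Schwarz inequality for $Q$ gives $S\le C\,Q(f,f)$. Letting $P'$ exhaust $P$, we get
\[
\sum_{p\in P}a_p^2f(p)^2\le C(s-h)\sum_{p\in P}f(p)^2 .
\]
Hence $a_p^2\le C(s-h)$ for some $p\in P$. Move this $p$ to $o$ by an element of $\Gamma$. Then $r$ becomes the distance from a point of $\Gamma o$. Taking $R=j$ and $s$ close enough to $h$, we obtain points $p_j\in\Gamma o$ satisfying \eqref{almost}.

If $p_j$ does not tend to infinity, then a subsequence is equal to a fixed point $p$, and $\Delta d(p,\cdot)=h$. Testing with $(\eps-d(p,\cdot))_+$ gives $\vol(B_\eps(p))\le h\eps\vol(B_\eps(p))$. This is false for small $\eps$.
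\end{proof}

\section{The general regularity theorem}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Repeated indices are summed.

\textit{Step 1. The functions in $\cB$ define a $C^1$ atlas and a continuous Riemannian metric.}

Fix $x_0$, and choose $b_1,\dots,b_n\in\cB$ such that the vectors $v_{x_0}(b_i)$ are orthonormal. Put $F=(b_1,\dots,b_n)$ and $g^{ij}(x)=G(b_i,b_j;x)$. By (i), near $x_0$ this matrix has a continuous inverse $g_{ij}$, and the vectors $v_x(b_i)$ form a basis of $\bR^n$.

Write $\delta^i=b_i(z)-b_i(y)$. Expanding the unit vector $u$ of (ii) in this basis, we get, uniformly for $y,z$ near $x_0$,
\begin{align}
g_{ij}(z)\delta^i\delta^j&=(1+o(1))\,d(y,z)^2,\label{metric}\\
b(z)-b(y)&=G(b,b_i;z)\,g_{ij}(z)\,\delta^j+o(d(y,z))\qquad(b\in\cB).\label{diff}
\end{align}
By \eqref{metric}, $F$ is bi-Lipschitz on a small closed ball $\bar B$ around $x_0$.

We claim that $F$ is open on the open ball $B$. Let $x\in B$ and $a\in\bR^n$, and let $z$ minimize $|F-a|$ on $\bar B$. If $a$ is close to $F(x)$, then $z\in B$, because $F$ is injective. Suppose $F(z)\ne a$. As $v_z$ is surjective, there are $b\in\cB$ and $\kappa>0$ with
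\[
G(b,b_i;z)=\kappa\,(b_i(z)-a_i)\quad\text{for all }i .
\]
Let $y$ be the point at distance $t$ from $z$ on a descending ray of $b$. Since $b(z)-b(y)=t$, the vector $u$ in (ii) tends to $v_z(b)$ as $t\to0$. Therefore
\[
F(y)=F(z)-t\kappa\,(F(z)-a)+o(t).
\]
This contradicts the choice of $z$, and proves the claim.

Thus $F$ is a chart. By \eqref{diff} and (i), every $b\in\cB$ is $C^1$ in this chart, so these charts are $C^1$-compatible. By \eqref{metric}, curves have the same length for $d$ and for the continuous metric $g=g_{ij}dx^idx^j$. So $d$ is the distance of $g$, and $\cH^n=\rho\,dx$ with $\rho=\sqrt{\det g_{ij}}$. Also $\ip{db}{db'}_g=G(b,b';\cdot)$ by \eqref{diff}. Hence the differentials $db$, $b\in\cB$, fill the unit cotangent sphere at each point.

\textit{Step 2. Every $b\in\cB$ is in $W^{2,p}_{loc}$ for all $p<\infty$.}

Apply (iii) to the coordinate functions $x^i=b_i$. This gives
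\begin{equation}\label{coord}
\int\rho\,g^{ij}\partial_j\varphi\,dx=-h\int\rho\,\varphi\,dx\qquad(i=1,\dots,n)
\end{equation}
for Lipschitz $\varphi$ with compact support, and by density for compactly supported $\varphi\in W^{1,1}$. Let $w\in W^{2,p}_{loc}$ with $p>n$. Take $\varphi=\psi\,\partial_iw$ in \eqref{coord} and sum over $i$. We obtain
\begin{equation}\label{nondiv}
\int\rho\,g^{ij}\partial_iw\,\partial_j\psi\,dx=-\int\rho\,\psi\,Lw\,dx,
\qquad L=g^{ij}\partial_i\partial_j+h\sum_i\partial_i .
\end{equation}

The coefficients of $L$ are continuous. So on a small coordinate ball $\Omega$ there is $w\in W^{2,p}_{loc}(\Omega)\cap C(\bar\Omega)$ with $Lw=h$ in $\Omega$ and $w=b$ on $\partial\Omega$ \cite[Corollary 9.18]{GiTr}. By \eqref{nondiv} and (iii), $w-b$ is a weak solution of $\partial_j(\rho g^{ij}\partial_i(w-b))=0$. Testing with $(\pm(w-b)-\eps)_+$ shows that $w=b$. Thus
\begin{equation}\label{Lb}
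b\in W^{2,p}_{loc},\qquad Lb=h .
\end{equation}
In particular $b\in C^{1,\alpha}_{loc}$ for every $\alpha<1$.

\textit{Step 3. Smoothness.}

Let $m=n(n+1)/2$. By Step 1, we can choose $c_1,\dots,c_m\in\cB$ such that the tensors $dc_a\otimes dc_a$ form a basis of the symmetric $2$-tensors at $x_0$. They remain a basis on a neighborhood $U$ of $x_0$. On $U$, the equations
\[
g^{ij}\,\partial_ic_a\,\partial_jc_a=1\qquad(a=1,\dots,m)
\]
form an invertible linear system for the $g^{ij}$. So $g^{ij}$ is a smooth function of the first derivatives of the $c_a$.

If all $b\in\cB$ are in $C^{k+1,\alpha}_{loc}(U)$, it follows that $g^{ij}\in C^{k,\alpha}_{loc}(U)$. Then \eqref{Lb} and Schauder theory \cite[Theorem 9.19]{GiTr} show that all $b\in\cB$ are in $C^{k+2,\alpha}_{loc}(U)$. By Step 2 this induction starts at $k=0$. So $g$ and all $b\in\cB$ are smooth on $U$. The transition maps have components in $\cB$, so they are smooth too.
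\end{proof}

\section{Rigidity with respect to a lower curvature bound}

In this section $X$ and $\Gamma$ are as in Theorem \ref{thm:lower}, and $4\lambda_0=h^2$. The space $X$ is Gromov hyperbolic, with $\partial X=\partial\Gamma$. Since $\dim\partial\Gamma\ge1$, the group $\Gamma$ is non-elementary. So $h>0$, and $\Gamma$ acts minimally on $\partial X$.

Let $\cB$ be the set of horofunctions $b$ with $\Delta b=h$. If uniformly Lipschitz functions converge locally uniformly, their gradients converge weakly in $L^2_{loc}$. Hence $\cB$ is compact and, by Lemma \ref{lem:almost}, nonempty. It is $\Gamma$-invariant.

\begin{lem}\label{lem:boundary}
The map $e:\cB\to\partial X$ is a homeomorphism.
\end{lem}

\begin{proof}
By minimality $e$ is surjective, so it remains to prove injectivity. Let $e(b)=e(b')$, and put $w=b-b'$. This function is harmonic and $2$-Lipschitz. It is nondecreasing along descending rays of $b'$, and nonincreasing along descending rays of $b$.

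Fix a ray $\sigma$ with endpoint $e(b)$, and let $x\in X$. By following the two descending rays from $x$, we see that for all large $t$
\begin{equation}\label{minmax}
\min_{\bar B_{C_0}(\sigma(t))}w\ \le\ w(x)\ \le\ \max_{\bar B_{C_0}(\sigma(t))}w .
\end{equation}
In particular, the oscillation of $w$ on $X$ is at most $4C_0$.

Choose $t_j\to\infty$ and $\gamma_j\in\Gamma$ such that $\gamma_j\sigma(t_j)$ converges to a point $q$ and $w\circ\gamma_j^{-1}$ converges locally uniformly. The limit $w_\infty$ is harmonic, and $\inf w\le w_\infty\le\sup w$. Since \eqref{minmax} holds for every $x$, the function $w_\infty$ attains both $\sup w$ and $\inf w$ on $\bar B_{C_0}(q)$. By (R3) it is constant. So $w$ is constant, and $w(o)=0$ gives $b=b'$.
\end{proof}

By (R4) and (R1), for $b,b'\in\cB$ the function $\ip{\nabla b}{\nabla b'}$ has a $2\Lambda$-Lipschitz representative. We denote it by $G(b,b';\cdot)$. If $b_j\to b$ in $\cB$, then $\nabla b_j\to\nabla b$ strongly in $L^2_{loc}$, because all these gradients have norm $1$. Together with the uniform Lipschitz bound, this shows that $G$ is continuous on $\cB\times\cB\times X$.

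The next lemma turns almost everywhere estimates into estimates along every descending ray.

\begin{lem}\label{lem:ray}
Let $b\in\cB$, and let $\psi$ be Lipschitz. Suppose that $|\ip{\nabla\psi}{\nabla b}-\alpha|\le c$ a.e., where $\alpha$ and $c$ are continuous functions. Then every descending ray $\sigma$ of $b$ satisfies
\[
|(\psi\circ\sigma)'+\alpha\circ\sigma|\le c\circ\sigma\quad\text{for a.e.\ }t .
\]
\end{lem}

\begin{proof}
Let $\ell$ be the Lipschitz constant of $\psi$. Almost everywhere,
\[
|\nabla(b+\eps\psi)|^2\le1+2\eps\alpha+2|\eps|c+\eps^2\ell^2 .
\]
The right side is continuous. By (R1), it bounds $(\Lip(b+\eps\psi))^2$ at every point. So it bounds $(1-\eps(\psi\circ\sigma)'(t))^2$ at $\sigma(t)$, whenever the derivative exists. Let $\eps\to0$ from both sides.
\end{proof}

\begin{lem}\label{lem:sphere}
For every $x\in X$ there is a homeomorphism $v_x:\cB\to S^{n-1}$ with $\ip{v_x(b)}{v_x(b')}=G(b,b';x)$.
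\end{lem}

\begin{proof}
By (R2) and continuity, $G(\cdot,\cdot\,;x)$ is a positive semidefinite kernel of rank at most $n$ for every $x$. Its diagonal is $1$. So it is the Gram kernel of a map $v_x:\cB\to S^{n-1}$, and this map is continuous.

We show that $v_x$ is injective. Suppose that $G=G(b,b';\cdot)$ equals $1$ at $x$. By (R4), $\Hess b(\nabla b,\cdot)=0$ and $\Hess b'(\nabla b',\cdot)=0$. Hence
\[
|\ip{\nabla G}{\nabla b}|=|\Hess b'(\nabla b-\nabla b',\nabla b-\nabla b')|\le2\Lambda(1-G)\quad\text{a.e.}
\]
Let $\sigma$ be a descending ray of $b$ from $x$. Lemma \ref{lem:ray} gives $|(G\circ\sigma)'|\le2\Lambda(1-G\circ\sigma)$, so $G\circ\sigma\equiv1$ by Gronwall's inequality. Apply Lemma \ref{lem:ray} again with $\psi=b'$, $\alpha=G$ and $c=0$. It shows that $\sigma$ is also a descending ray of $b'$. So $e(b)=e(b')$, and $b=b'$ by Lemma \ref{lem:boundary}.

Thus $v_x$ embeds $\cB\cong\partial\Gamma$ in $S^{n-1}$. A subset of $S^{n-1}$ of dimension $n-1$ has an interior point \cite[Theorem IV.3]{HW}. So $\cB$ has an open subset homeomorphic to $\bR^{n-1}$. By minimality its translates cover $\cB$, and $\cB$ is a closed $(n-1)$-manifold. By invariance of domain, $v_x(\cB)$ is open and closed in the connected space $S^{n-1}$.
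\end{proof}

\begin{lem}\label{lem:taylor}
For all $y\ne z$ there is $b^*\in\cB$ such that
\begin{equation}\label{taylor}
|b(z)-b(y)-d(y,z)\,G(b,b^*;z)|\le\tfrac\Lambda2\,d(y,z)^2\quad\text{for all }b\in\cB .
\end{equation}
\end{lem}

\begin{proof}
Fix $y$, and write $d_y=d(y,\cdot)$ and $\ell=d(y,z)$. Apply (R5) to the normalized measures on $B_\eps(z)$ and $B_\eps(y)$, and let $\eps\to0$. The optimal dynamical plans subconverge to a probability measure $\pi$ on constant speed geodesics $\sigma:[0,1]\to X$ from $z$ to $y$. It satisfies
\[
\Big|\int\big(b(\sigma(t))-b(z)\big)\,d\pi(\sigma)-t\big(b(y)-b(z)\big)\Big|\le\tfrac\Lambda2\,t(1-t)\,\ell^2 .
\]
Divide by $t$ and let $t\to0$. By Lemma \ref{lem:first} with $u=d_y$, for each $b\in\cB$ and a.e.\ $z$,
\begin{equation}\label{taylor2}
|b(z)-b(y)-\ell\,\ip{\nabla b}{\nabla d_y}(z)|\le\tfrac\Lambda2\,\ell^2 .
\end{equation}

Let $\cB'\subset\cB$ be countable and dense. For a.e.\ $z$, the Gram kernel at $z$ of the unit vectors $\nabla d_y$ and $\nabla b$, $b\in\cB'$, has rank at most $n$ by (R2). The vectors $v_z(b)$, $b\in\cB'$, already span $\bR^n$. So there is a unit vector $u$ with $\ip{\nabla b}{\nabla d_y}(z)=\ip{v_z(b)}{u}$ for all $b\in\cB'$. By Lemma \ref{lem:sphere}, $u=v_z(b^*)$ for some $b^*\in\cB$.

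Now \eqref{taylor2} gives \eqref{taylor} for a.e.\ $z$ and all $b\in\cB'$. It extends to all $z$ and $b$, because $G$ is continuous and $\cB$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Symmetric spaces satisfy $4\lambda_0=h^2$ \cite{W}. Conversely, assume this equality. By Lemmas \ref{lem:sphere} and \ref{lem:taylor}, Theorem \ref{thm:general} applies to $\cB$. So $X$ is a smooth Riemannian manifold, and every unit vector has the form $-\nabla b(x)$ with $b\in\cB$. The geodesic in this direction is the descending ray of $b$ from $x$, so it is minimizing. Thus $X$ has no cut points. It is therefore simply connected and has no conjugate points.

Let $\beta$ be the Busemann function of a geodesic ray with endpoint $\xi$, and let $b\in\cB$ satisfy $e(b)=\xi$. Suppose that $\beta$ is differentiable at $x$, and let $\tau$ be a descending ray of $\beta$ from $x$. Its endpoint is $\xi$. It is also a descending ray of some $b'\in\cB$, and $b'=b$ by Lemma \ref{lem:boundary}. So $\nabla\beta(x)=-\tau'(0)=\nabla b(x)$. Hence $\beta-b$ is constant, and $\beta$ is smooth with $\Delta\beta=h$.

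The closed manifold $X/\Gamma$ is therefore asymptotically harmonic. It is not flat, since $h>0$. Theorem \ref{thm:zimmer} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alex}]
Since $\partial M=\emptyset$, we have $H_n(M;\mathbb Z_2)\ne0$ \cite{GP}. So $\Gamma=\pi_1(M)$ is torsion-free with $\operatorname{cd}\Gamma\ge n$. By Bestvina--Mess \cite{BM}, $\dim\partial\Gamma=\operatorname{cd}\Gamma-1\ge n-1$. Apply Theorem \ref{thm:lower} to $\tM$.
\end{proof}

\section{Rigidity with respect to an upper curvature bound}

In this section $X=\tM$ and $\Gamma=\pi_1(M)$ are as in Theorem \ref{thm:upper}. In both cases of the theorem, $X$ is not flat. Since $X$ is geodesically complete, $\Gamma$ is then non-amenable \cite{AB}, and so $h>0$.

For $\xi\in\partial X$, let $b_\xi$ be the Busemann function vanishing at $o$. Let $\Phi^\xi_t(x)$ be the point at distance $t$ from $x$ on the ray to $\xi$. The maps $\Phi^\xi_t$ are $1$-Lipschitz and form a semigroup. Define
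\[
A=\{\xi\in\partial X:\ (\Phi_t^\xi)_*\vol=e^{ht}\vol\ \text{ for all }t\ge0\}.
\]
This set is closed and $\Gamma$-invariant.

\begin{lem}\label{lem:flow}
The set $A$ is nonempty, and $\Delta b_\xi=h$ for every $\xi\in A$.
\end{lem}

\begin{proof}
Take $p_j$ from Lemma \ref{lem:almost}. We may assume that $p_j\to\xi\in\partial X$. Let $\Phi^j_t$ move each point toward $p_j$ at unit speed, stopping at $p_j$. These maps form a $1$-Lipschitz semigroup and converge locally uniformly to $\Phi_t^\xi$.

Let $\psi$ be $1$-Lipschitz with support in $B_R(o)$, and put $I_j(t)=\int\psi\circ\Phi_t^j$. For $t\in[0,1]$, the function $\psi\circ\Phi^j_t$ is $1$-Lipschitz with support in $B_{R+1}(o)$. The function $I_j$ is Lipschitz. By Lemma \ref{lem:first} and \eqref{almost}, its right derivative is
\[
-\int\ip{\nabla(\psi\circ\Phi^j_t)}{\nabla r_j}=hI_j(t)+o(1),
\]
uniformly in $t\in[0,1]$. Letting $j\to\infty$ gives
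\begin{equation}\label{scaling}
\int\psi\circ\Phi_t^\xi=e^{ht}\int\psi .
\end{equation}
By the semigroup property this holds for all $t\ge0$, so $\xi\in A$.

For any $\xi\in A$, differentiating \eqref{scaling} at $t=0$ by Lemma \ref{lem:first} gives $\Delta b_\xi=h$.
\end{proof}

\begin{lem}\label{lem:density}
Let $\xi\in A$. If $x_1,\dots,x_k$ are distinct points and $\Phi_t^\xi(x_i)=z$ for all $i$, then
\[
\theta(x_1)+\dots+\theta(x_k)\le e^{ht}\theta(z).
\]
\end{lem}

\begin{proof}
For small $r$ the balls $B_r(x_i)$ are disjoint. They lie in $(\Phi_t^\xi)^{-1}(B_r(z))$, which has volume $e^{ht}\vol(B_r(z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}(1)]
The group $\Gamma$ contains a rank one element and is not virtually cyclic. So it acts minimally on its limit set, which is $\partial X$ \cite{BaBu,Ha}. By Lemma \ref{lem:flow}, $A=\partial X$.

\textit{Step 1. Geodesics do not branch.}

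Every segment extends to a ray. So Lemma \ref{lem:density} with $k=1$ gives
\[
\theta(x)\le e^{h\,d(x,y)}\theta(y)\quad\text{for all }x,y\in X.
\]
Since $\theta=1$ on a set of positive measure, $\theta$ is finite, positive and continuous. In particular $\vol$ has full support. As $\theta=1$ a.e., we get $\theta\equiv1$.

Suppose that two geodesics branch. Near the branching point there are segments $[x_1,z]$ and $[x_2,z]$, of the same arbitrarily small length $t$, which share a terminal subsegment and have $x_1\ne x_2$. Extend this subsegment beyond $z$ to a ray with endpoint $\xi$. Then $\Phi^\xi_t(x_1)=\Phi^\xi_t(x_2)=z$, and Lemma \ref{lem:density} gives $2\le e^{ht}$. This is false for small $t$.

By Berestovskii's theorem \cite{Be} (see also \cite[Theorem 1.3]{LN}), every tangent cone of $X$ is now isometric to $\bR^n$.

\textit{Step 2. Theorem \ref{thm:general} applies to $\cB=\{b_\xi:\xi\in\partial X\}$.}

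Let $-v_x(b_\xi)$ be the direction at $x$ of the ray to $\xi$. The map $v_x$ is onto the unit sphere, and $G(b_\xi,b_\eta;x)=\cos\angle_x(\xi,\eta)$.

The angle is upper semicontinuous in $(x,\xi,\eta)$ \cite[II.9.2]{BH}. To see lower semicontinuity, we argue as in \cite{KK}. Let $(x_j,\xi_j,\eta_j)\to(x,\xi,\eta)$. Choose $\zeta_j$ with $\angle_{x_j}(\eta_j,\zeta_j)=\pi$, and pass to a subsequence with $\zeta_j\to\zeta$. Then $\angle_x(\eta,\zeta)=\pi$, and
\[
\liminf_j\angle_{x_j}(\xi_j,\eta_j)=\pi-\limsup_j\angle_{x_j}(\xi_j,\zeta_j)\ge\pi-\angle_x(\xi,\zeta)=\angle_x(\xi,\eta).
\]
So $G$ is jointly continuous, which gives (i).

Given $y\ne z$, let $\sigma$ be a ray from $z$ through $y$, with endpoint $\zeta$. The first variation formula gives
\[
b_\xi(z)-b_\xi(y)=\int_0^{d(y,z)}G(b_\xi,b_\zeta;\sigma(t))\,dt .
\]
Since $\partial X$ is compact, (ii) follows with $u=v_z(b_\zeta)$. Condition (iii) is Lemma \ref{lem:flow}.

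Hence $M$ is a smooth closed manifold of nonpositive curvature, and it is asymptotically harmonic with $h>0$. We conclude by Theorem \ref{thm:zimmer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}(2)]
The rank rigidity theorem of \cite{RR} states the following for a proper, geodesically complete $CAT(0)$ space with a geometric action of $\Gamma$. The space contains a $\Gamma$-periodic rank one geodesic, or is a nontrivial metric product, or is a higher rank symmetric space or Euclidean building. In view of (1), we only need to exclude an irreducible Euclidean building.

Give such a building its thick simplicial structure \cite[Section 4.9]{KL}. Let $\xi\in A$, and choose an apartment whose boundary contains $\xi$. The normals to its walls span $\bR^n$, so some wall is transversal to $\xi$. Let $p$ be an interior point of a codimension one face in this wall.

The ray from $p$ to $\xi$ enters the interior of one chamber at this face. By thickness, the ray extends backward into two other chambers. So for small $t$ there are points $x_1\ne x_2$ and $z$, all interior to chambers, with $\Phi_t^\xi(x_1)=\Phi_t^\xi(x_2)=z$. All three have density $1$. Lemma \ref{lem:density} gives $2\le e^{ht}$, a contradiction for small $t$.
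\end{proof}

\section{Pinching with respect to a lower Ricci bound}

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
Suppose that the theorem fails. Then there are manifolds $M_j$ which satisfy the hypotheses with $\eps=1/j$ and violate the conclusion. Let $(X_j,d_j,o_j)$ be their pointed universal covers, and $\Gamma_j=\pi_1(M_j)$. Each $\Gamma_j$ is torsion-free and hyperbolic, with $\dim\partial\Gamma_j=n-1$ \cite{BM}.

\textit{Step 1. The sequence does not collapse.}

By Kapovitch--Wilking \cite[Theorem 6]{KW}, there is $\eps_0=\eps_0(n,D)>0$ with the following property. For some $\eps_j\ge\eps_0$, a nilpotent normal subgroup $N_j\subset\Gamma_j$ has finite index in the image of $\pi_1(B_{\eps_j}(p),p)\to\pi_1(M_j,p)$ for every $p\in M_j$.

A torsion-free non-elementary hyperbolic group has no nontrivial nilpotent normal subgroup. So these images are finite, hence trivial. Thus every nontrivial element of $\Gamma_j$ moves every point of $X_j$ by at least $\eps_0$. Gromov's systolic inequality \cite{Gr} gives $\vol(M_j)\ge c(n)\eps_0^n$.

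After passing to a subsequence, $(X_j,o_j,\vol)$ converges to an $RCD(-(n-1),n)$ space $(X,o,\cH^n)$ \cite{CC,DG}.

\textit{Step 2. The groups stabilize.}

The set $S_j=\{\gamma:d_j(o_j,\gamma o_j)<3D\}$ has bounded cardinality, by Step 1 and the Bishop--Gromov inequality. The group $\Gamma_j$ has a presentation with generators $S_j$ and relations of length three \cite[I.8.10]{BH}. So we may assume that all $(\Gamma_j,S_j)$ are the same marked group $(\Gamma,S)$. Subdividing geodesics gives
\[
|\gamma|_S\le D^{-1}d_j(o_j,\gamma o_j)+1,\qquad d_j(o_j,\gamma o_j)\le3D|\gamma|_S .
\]
After passing to a further subsequence, the actions converge to an isometric action of $\Gamma$ on $X$. By these inequalities and Step 1, it is free, properly discontinuous and cocompact. Moreover $M_j\to X/\Gamma$.

\textit{Step 3. The limit satisfies $4\lambda_0=h^2$.}

A compactly supported Lipschitz function on $X$ is an $L^2$ limit of Sobolev functions on $X_j$ whose energies converge to its energy \cite{GMS}. Hence $\lambda_0(X)\ge\limsup_j\lambda_0(X_j)$.

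Fix $L>0$. For large $j$, we have $d_j(o_j,\gamma o_j)\le L+2D+1$ for the finitely many $\gamma$ with $d(o,\gamma o)\le L+2D$. Cut a geodesic of $X$ into pieces of length at most $L$, and replace the division points by nearest orbit points. This gives
\[
d_j(o_j,\gamma o_j)\le\Big(\frac{d(o,\gamma o)}L+1\Big)(L+2D+1)\quad\text{for all }\gamma\in\Gamma .
\]
The volume entropy is the growth rate of an orbit, so $h(X_j)\ge\frac{L}{L+2D+1}h(X)$ for large $j$. Letting $L\to\infty$, we get $\liminf_jh(X_j)\ge h(X)$. Therefore $4\lambda_0(X)\ge h(X)^2$, and equality holds by \eqref{brooks}.

By Theorem \ref{thm:lower}, $X/\Gamma$ is a smooth locally symmetric $n$-manifold of negative curvature. By Cheeger--Colding \cite[Theorem A.1.12]{CC}, $M_j$ is diffeomorphic to $X/\Gamma$ for large $j$. This contradicts the choice of $M_j$.
\end{proof}

\end{document}
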